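# Exact limits and optimal densities for variable density Fourier sampling of stationary images

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much can be recovered from variable density Fourier samples of a random image. The image is a circularly symmetric complex field in $d\ge1$ dimensions, generated from independent noise by an arbitrary shift-equivariant map. For every continuous sampling density and every noise level, we prove an exact variational formula for the limiting mutual information. It also determines the optimal mean squared error, away from phase transitions. We then use the formula to choose the density. For every such image model, Fourier sampling achieves arbitrarily small error at any rate above the information dimension. For random piecewise constant images we give an explicit density, computed from the shapes of the regions, that needs asymptotically one sample per region, however long the edges are. No linear measurement scheme can use fewer.

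## 1. Introduction

In Fourier imaging, an image with $n=N^d$ pixels is reconstructed from noisy values of its discrete Fourier transform on a set of frequencies. This set is usually drawn at random from a nonuniform density. Two questions follow. How well can one do with a given density? And which density suits a given class of images?

Compressed sensing answers both with sufficient conditions, which hold up to constants and logarithmic factors. A density is then called optimal if it optimizes such a condition. In this paper we give exact answers for a statistical image model. Suppose that the frequency $\theta\in\mathbb T^d$ is sampled with probability $p(\theta)$, at signal-to-noise ratio (SNR) $\gamma$. We prove that

$$
\lim_{N\to\infty}\frac1n I(\text{image};\text{samples})=\inf_u\Big\{\mathcal I(\gamma u)+\int_{\mathbb T^d}D\big(p(\theta)\,\|\,u(\theta)\big)\,d\theta\Big\}.\tag{1.1}
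$$

Here $D$ is the binary relative entropy, and $\mathcal I(\gamma u)$ is the information per pixel when *every* frequency is observed, with SNR $\gamma u(\theta)$. Undersampling is thus reduced to denoising in coloured noise.

### 1.1. Previous work

Variable density sampling for Total Variation (TV) minimization was analysed by Krahmer & Ward [14] and Poon [22]. Adcock, Dexter & Xu [1] showed that $m\gtrsim_d s\log^2(s)\log^4(N)$ samples recover all images with approximately $s$-sparse gradient, in any dimension. Their densities do not depend on the image. They point out that a good density should reflect the geometry of the edges, as is understood for wavelets [2], and they leave this open.

For statistical priors, Jalal et al. [11] bound the number of Gaussian measurements by an approximate covering number. The corresponding bounds of Adcock & Huang [3] for subsampled unitary matrices also involve a coherence. The information dimension is the sharp threshold for independent pixels and freely chosen matrices [26]. It is attained by Gaussian matrices for certain mixing processes [12], and by Hadamard matrices for independent pixels [10].

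Exact formulas for the information are known for independent pixels and Gaussian matrices [5, 23]. They are also known for rotationally invariant matrices at high temperature [16]. For Bernoulli–Gaussian pixels and uniform sampling, Tulino, Caire, Verdú & Shamai [25] derived a formula for Haar matrices by the replica method, and conjectured it for the Fourier matrix. The relative entropy term in (1.1) appears in their work, with constant $p$ and $u$.

These formulas do not cover imaging. There the pixels are dependent and the density is not constant. The Fourier matrix then differs from a Haar matrix even for Gaussian images, and the unknown $u$ has to be a function of frequency.

### 1.2. Contributions

**1.** We prove (1.1) for a general class of stationary image models, for all continuous densities and all noise levels (Theorem 3.1). We deduce the optimal mean squared error (Theorem 3.2).

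**2.** For every such model, we show that error $\Delta>1/\gamma$ is achieved by Fourier sampling at any rate above $\mathcal I(\gamma)/\log(1+\gamma\Delta)$ (Theorem 4.1). There is no coherence factor and no logarithm of $N$.

**3.** For random piecewise constant images, we give an explicit density that attains the exact threshold for all linear measurements (Theorem 4.2). The threshold is the number of regions, which can be far smaller than the gradient sparsity.

### 1.3. Scope

The results are asymptotic, at a fixed sampling rate, with $N$ a power of two. They concern the average error of the best estimator. They are therefore a benchmark for TV minimization and other decoders, and they do not provide an efficient algorithm. The images are complex and circularly symmetric. Formula (1.1) is false as stated for real images (Remark 3.3).

### 1.4. Outline

Section 2 fixes the model. Section 3 states the exact formulas and §4 applies them to the choice of density. The proofs are in §5 and §6. Appendix A collects facts about Gaussian channels.

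## 2. Preliminaries

### 2.1. Notation

Let $[N]=\{0,\dots,N-1\}$, $n=N^d$ and $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Logarithms are natural. The letter $Z$ denotes a standard circular complex Gaussian vector, independent of everything else. We write

$$
D(p\|u)=p\log\frac pu+(1-p)\log\frac{1-p}{1-u}.
$$

A *profile* is a nonnegative vector $a=(a_\omega)_{\omega\in[N]^d}$, and $\langle a\rangle=n^{-1}\sum_\omega a_\omega$. A function on $\mathbb T^d$ defines the profile $a_\omega=a(\omega/N)$. Operations on profiles are entrywise.

### 2.2. Random images

**Definition 2.1 (Image model).** An *image model* is a complex random field $X=(X_t)_{t\in\mathbb Z^d}$ such that:

1. $X_t=\Phi((\zeta_{t+s})_{s\in\mathbb Z^d})$, for a measurable map $\Phi$ and i.i.d. variables $\zeta_s$;
2. $P=\mathbb E|X_0|^2<\infty$;
3. $e^{i\phi}X$ has the same law as $X$ for every $\phi\in\mathbb R$.

The map $\Phi$ need not be linear, continuous or local. Examples include circular Gaussian fields with a spectral density, convolutional sparse models with circular coefficients, and the piecewise constant images of §4.2. The image at resolution $N$ is the restriction $X^N$ of $X$ to $[N]^d$.

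### 2.3. The Discrete Fourier Transform and recovery problem

We use the unitary transform

$$
\hat X_\omega=n^{-1/2}\sum_{t\in[N]^d}e^{-2\pi i\omega\cdot t/N}X_t .
$$

A *density* is a continuous function $p:\mathbb T^d\to[0,1]$, and its *rate* is $\int p$. Let $\xi_\omega$ be independent Bernoulli variables with means $p_\omega$, independent of $X$. The data are $\xi$ and $Y=\sqrt\gamma\,\xi\hat X+Z$, where $\gamma>0$. The smallest possible error per pixel is

$$
\operatorname{mse}_N(p,\gamma)=n^{-1}\,\mathbb E\big\|X^N-\mathbb E[X^N\mid Y,\xi]\big\|^2 .
$$

### 2.4. Information

For a profile $a$, put

$$
I_N(a)=n^{-1}I(X^N;\sqrt a\,\hat X+Z).
$$

Let $v_\omega(a)$ be the minimum mean squared error for $\hat X_\omega$ given this observation. For continuous $a\geq 0$ the limit $\mathcal I(a)=\lim_NI_N(a)$ exists (Lemma 5.6). Finally, let

$$
J_N(p,\gamma,h)=\mathbb E\,I_N(h+\gamma\xi),\qquad h\ge0 .
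$$

For $h=0$ this is the information in the samples. The parameter $h$ adds a noisy copy of the whole image. It lets us obtain the error by differentiation.

## 3. Main results on Fourier sampling

### 3.1. Information

**Theorem 3.1 (Variable density Fourier sampling, information).** *For every image model, every density $p$, and all $\gamma>0$ and $h\ge0$,*

$$
\lim_{N\to\infty}J_N(p,\gamma,h)=\mathcal J(p,\gamma,h):=\inf_u\Big\{\mathcal I(h+\gamma u)+\int_{\mathbb T^d}D(p\|u)\Big\},
$$

*where the infimum is over continuous $u:\mathbb T^d\to(0,1)$.*

### 3.2. Error

The function $\mathcal J$ is concave in $h$. Let $\mathcal E(p,\gamma)$ be its right derivative at $h=0$.

**Theorem 3.2 (Variable density Fourier sampling, error).** *In the same setting, for every $0<\delta\le1$,*

$$
\limsup_{N\to\infty}\operatorname{mse}_N\big(p+\delta(1-p),\gamma+\delta\big)\ \le\ \mathcal E(p,\gamma)\ \le\ \liminf_{N\to\infty}\operatorname{mse}_N(p,\gamma).
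$$

It follows that $\mathcal E$ is nonincreasing along the curve $\delta\mapsto(p+\delta(1-p),\gamma+\delta)$. Hence $\operatorname{mse}_N\to\mathcal E$ at all but countably many points of this curve.

### 3.3. Discussion

The image model enters only through $\mathcal I$, and the density only through $D$. For a Gaussian field with spectral density $S$ we have $\mathcal I(a)=\int\log(1+aS)$, and the infimum is the expected $\int p\log(1+\gamma S)$. For other fields the variational problem need not be convex. Its minimizer can then jump as $p$ grows, which produces a sudden change in the error.

**Remark 3.3 (Real images).** Take independent real standard Gaussian pixels and $p\equiv1/2$. The frequencies $\omega$ and $-\omega$ carry the same data. So the information is asymptotic to $\frac38\log\gamma$ as $\gamma\to\infty$, whereas (1.1) gives $\frac12\log\gamma$. Condition 3 of Definition 2.1 therefore cannot simply be dropped.

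## 4. Choice of sampling density

### 4.1. General image models

**Theorem 4.1 (Existence of efficient densities).** *Let $X$ be an image model, let $\gamma,\Delta>0$ with $\gamma\Delta>1$, and let*

$$
R>\frac{\mathcal I(\gamma)}{\log(1+\gamma\Delta)} .
$$

*Then some density $p$ of rate at most $R$ satisfies $\limsup_N\operatorname{mse}_N(p,\gamma)\le\Delta$.*

The quantity $\underline d=\liminf_{\gamma\to\infty}\mathcal I(\gamma)/\log\gamma$ is the lower information dimension per pixel, counted in complex dimensions. Theorem 4.1 shows that any rate above $\underline d$ gives arbitrarily small error, for a suitable density and small enough noise.

For comparison, suppose that $Rn$ arbitrary orthonormal measurements give limiting error at most $C/\gamma$ for all large $\gamma$. The chain rule and (A.1) give $\mathcal I(\gamma)\le R\log(1+\gamma P/R)+C$, so $R\ge\underline d$. This converse uses a stronger error criterion than Theorem 4.1. In the next result the two criteria agree.

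### 4.2. Piecewise constant images

Consider a random partition of $\mathbb Z^d$ into finite connected cells, generated shift-equivariantly from i.i.d. variables. Give each cell an independent standard circular Gaussian value. This is an image model: attach an independent Gaussian to each site, and let each cell use the one at its lexicographically first site.

Let $C_0$ be the cell containing the origin, and define

$$
p_*(\theta)=\mathbb E\,\Big|\frac1{|C_0|}\sum_{t\in C_0}e^{-2\pi i\theta\cdot t}\Big|^2,\qquad \rho=\mathbb E\frac1{|C_0|}.\tag{4.1}
$$

Then $\rho$ is the number of cells per pixel. By Parseval's identity, $p_*$ is a density of rate $\rho$.

**Theorem 4.2 (One sample per region).**

*(a) For every $0<\delta\le1$, the density $p=p_*+\delta(1-p_*)$ satisfies*

$$
\lim_{\gamma\to\infty}\limsup_{N\to\infty}\operatorname{mse}_N(p,\gamma)=0 .
$$

*In particular, the error from noiseless samples tends to zero as $N\to\infty$.*

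*(b) Let $A_N$ be any matrices, independent of $X$, with at most $Rn$ rows. Every estimator of $X^N$ from $A_NX^N$ has mean squared error per pixel at least $\rho-R-o(1)$.*

The decoder in (a) does not know the partition. The density $p_*$ equals one at the zero frequency, and its decay is determined by the sizes and shapes of the cells. It is the average leverage score of the space of images with a given partition. Sampling by leverage scores is standard for a known subspace [6]. Here the subspace is unknown, and there is no oversampling factor.

For roughly round cells of diameter $\ell$, the gradient sparsity is of order $n/\ell$, while $\rho n$ is of order $n/\ell^d$. So for $d\ge2$ and large $\ell$, far fewer than $s$ samples suffice.

## 5. Proofs Part I: Theorems 3.1 and 3.2

### 5.1. Overview

The upper bound (§5.2) follows from the concavity of entropy power, due to Costa [7].

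We first prove the lower bound for images made of independent tiles (§5.3–§5.5). We trade samples continuously for a weak observation of all frequencies. This is in the spirit of adaptive interpolation [4] and Mourrat's Hamilton–Jacobi method [18]. The key step shows that a new sample is as informative as a Gaussian variable with the average error variance. It combines a conditional central limit theorem, a tool used for Gaussian matrices in [23], with a sharp threshold argument based on symmetry [8, 15, 24].

In §5.6 we compare a general image with a tiled one. This gives a formula in which $u$ could oscillate at the scale of single frequencies. In §5.7 we rule out such oscillation.

### 5.2. The upper bound

For a profile $z$, let $J_N(z)=\mathbb EI_N(z+\gamma\xi)$ and

$$
F_N(z)=\inf_{u\in(0,1)^n}\big\{I_N(z+\gamma u)+\langle D(p\|u)\rangle\big\}.
$$

**Lemma 5.1.** *$J_N(z)\le F_N(z)$ for every $N$ and $z$.*

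*Proof.* Let $U$ be a complex random variable and $W$ side information. Put $\varphi(a)=I(U;\sqrt aU+Z\mid W)$, so that $\varphi'(a)=v(a)$ is the minimum mean squared error. Linear estimation of the remaining error gives

$$
v(a')\le \frac{v(a)}{1+(a'-a)v(a)}\qquad\text{for }a'\ge a.
$$

Fix $u\in(0,1)$ and let $v=v(\gamma u)$. Apply this inequality on each side of $\gamma u$ and integrate. The result is

$$
\varphi(a)\le\varphi(\gamma u)+\log\big(1+(a-\gamma u)v\big),\qquad a\ge0 .
$$

The numbers $\alpha=1+\gamma(1-u)v$ and $\beta=1-\gamma uv$ are positive and satisfy $u\alpha+(1-u)\beta=1$. By Jensen's inequality, $p\log\alpha+(1-p)\log\beta\le D(p\|u)$. Hence

$$
p\varphi(\gamma)+(1-p)\varphi(0)\le\varphi(\gamma u)+D(p\|u).
$$

Apply this to each $U=\hat X_\omega$ in turn, with all other observations as $W$. ∎

### 5.3. Tiled images

Let $L$ and $M$ be powers of two, $H=\mathbb Z_L^d$ and $G=\mathbb Z_M^d$. A *tile* is a bounded random array $V\in\mathbb C^H$ whose law is invariant under cyclic shifts and under multiplication by unimodular constants. Write $i(a)=I(V;\sqrt a\,\hat V+Z)$.

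Take independent copies $V_b$, $b\in G$, and put

$$
\hat V_{k,j}=M^{-d/2}\sum_{b\in G}e^{-2\pi ik\cdot b/M}(\widehat{V_b})_j,\qquad k\in G,\ j\in H .
$$

These are normalized sums of bounded, centred, independent variables. So their fourth moments are bounded uniformly in $M$. We use three symmetries.

**(S1)** Suppose the $\hat V_{k,j}$ are observed with any fixed SNRs. Then the estimation errors have diagonal covariance and zero pseudo-covariance. Indeed, translations in $G\times H$ multiply the $\hat V_{k,j}$ by distinct characters, and they preserve the joint law of signal and observation. A global phase also preserves this law.

**(S2)** The law of $(\hat V_{k,\cdot})_k$ is invariant under $k\mapsto ak+k_0$ for odd $a$. This holds because the tiles can be permuted, and multiplied by individual phases.

**(S3)** Let $q$ be a power of two. Split a system of size $qM$ into $q^d$ independent systems $V^{(b)}$ of size $M$, according to the residue $b\in[q]^d$ of the tile index. Then

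$$
\hat V_{k+Mr,j}=q^{-d/2}\sum_{b\in[q]^d}e^{-2\pi i(k+Mr)\cdot b/(qM)}\hat V^{(b)}_{k,j},\qquad k\in[M]^d,\ r\in[q]^d .\tag{5.1}
$$

For fixed $k$ and $j$ this transformation is unitary. So if the SNRs do not depend on $r$, observing the large system is equivalent to observing the small systems independently.

Fix $p\in(0,1)^H$, $\gamma>0$ and $h\ge0$. For $t\in[0,1]$, let $\nu_t$ be the law of the set $\{j:x\le tp_j\}$, with $x$ uniform on $[0,1]$. The possible sets are nested, and $\nu_t=(1-t)\delta_\emptyset+t\nu_1$.

Given sets $A_k\subseteq H$ and $u\in[0,1]^H$, observe $\hat V_{k,j}$ with SNR

$$
h+\gamma\ \ \text{ if }j\in A_k,\qquad h+\gamma u_j\ \ \text{ otherwise}.
$$

Let $f_M(t,u)$ be the expected information per tile when the $A_k$ are independent with law $\nu_t$.

Make the sets equal along each fibre $\{k+Mr\}_r$. Lemma A.1 and (S3) then give $f_{qM}\ge f_M$. By (A.1), the $f_M$ are uniformly bounded and uniformly Lipschitz. Hence $f=\lim_Mf_M$ exists and is Lipschitz.

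Each $f_M$, and therefore $f$, is nondecreasing and concave in each $u_j$. It is also concave in $t$. To see this, give each $k$ its own parameter $t_k$. The result is multilinear, and its mixed second derivatives are nonpositive by (A.2). Finally, $f(0,u)=i(h+\gamma u)$.

**Proposition 5.2.** $\displaystyle f(1,0)\ge\min_{u\in(0,1)^H}\Big\{i(h+\gamma u)+\sum_jD(p_j\|u_j)\Big\}.$

### 5.4. Concentration of the error variance

Fix $0<t<1$ and $u\in[0,1)^H$. For a power of two $Q\le M$, let $K=\{k\in G:Qk=0\}$. Let $w_{k,j}$ be the minimum mean squared error for $\hat V_{k,j}$ after all sets $A_{k'}$ with $k'\in k+K$ have been replaced by $\emptyset$. It is a nonincreasing function of the remaining sets.

Let $\mathbb P_\tau$ be the product law in which each $A_k$ is drawn from $\nu_t$ and then replaced by $H$ with probability $\tau$.

**Lemma 5.3.** *Let $\varepsilon>0$ and $0<\tau_0\le1/4$. There is $Q$ such that, for all $M\ge Q$ and all $j$, some $\tau\in[\tau_0,2\tau_0]$ satisfies $\operatorname{Var}_\tau(w_{0,j})\le\varepsilon^2$.*

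*Proof.* Rescale $w_{0,j}$, by a constant independent of $M$, to a function $g$ with values in $[0,1]$. Let $L_kg=g-\mathbb E_kg$, where $\mathbb E_k$ averages over $A_k$. Since $g$ is smallest when $A_k=H$,

$$
-\frac d{d\tau}\mathbb E_\tau g=\frac1{1-\tau}\sum_k\mathbb E_\tau\big[g-g|_{A_k=H}\big]\ge\frac12\sum_k\|L_kg\|_1 .
$$

So some $\tau\in[\tau_0,2\tau_0]$ has $\sum_k\|L_kg\|_1\le B:=2/\tau_0$.

For $k\in K$ we have $L_kg=0$. Any $k\notin K$ has order at least $2Q$, so it has at least $Q$ distinct odd multiples. By (S2), the norm $\|L_kg\|_1$ is the same for all of them. Thus $\|L_kg\|_1\le B/Q$ for every $k$.

Let $g=\sum_Sg_S$ be the Efron–Stein decomposition. Then $L_kg=\sum_{S\ni k}g_S$. The nonzero atoms of the law of $A_k$ are bounded below, independently of $M$, $Q$ and $\tau\in[\tau_0,2\tau_0]$. So Theorem A.4 applies with a fixed $\sigma$. Splitting the sum at $|S|=\ell$ gives

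$$
\operatorname{Var}_\tau g\le\frac1\ell\sum_k\|L_kg\|_2^2+\sigma^{-2\ell}\sum_k\|L_kg\|_{4/3}^2\le\frac B\ell+\sigma^{-2\ell}B\sqrt{B/Q}.
$$

Here we used $|L_kg|\le1$, which implies $\|L_kg\|_2^2\le\|L_kg\|_1$ and $\|L_kg\|_{4/3}^2\le\|L_kg\|_1^{3/2}$. Choose $\ell$ large, and then $Q$. ∎

### 5.5. A differential inequality

Write $\partial^+$ for a right derivative.

**Lemma 5.4.** *For $0<t<1$ and $u\in[0,1)^H$,*

$$
\partial_t^+f(t,u)\ge\sum_jp_j\log\Big(1+\frac{1-u_j}{1-tp_j}\,\partial_{u_j}^+f(t,u)\Big).
$$

*Proof.* Put

$$
\mu_j=\frac{\partial^+_{u_j}f(t,u)}{\gamma(1-tp_j)},\qquad \psi_j(x)=\log\big(1+\gamma(1-u_j)x\big).
$$

We must show that $\partial_t^+f\ge\sum_jp_j\psi_j(\mu_j)$. Fix $0<\varepsilon<1$. We choose $\tau_0,Q,s,q$ in this order, and then let $M\to\infty$.

*Step 1: the variances.* Let $f_M^\tau$ be the information per tile under $\mathbb P_\tau$. By (A.1), $|f_M^\tau-f_M|\le C\tau$, with $C$ independent of $M$ and $u$.

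The error for $\hat V_{0,j}$ is at most $w_{0,j}$, which is independent of $A_0$. Also $\mathbb P_\tau(j\notin A_0)\le1-tp_j$. The I–MMSE relation, (S2) and concavity in $u_j$ therefore give, for small $\eta>0$,

$$
\gamma(1-tp_j)\,\mathbb E_\tau w_{0,j}\ge\partial^+_{u_j}f_M^\tau\ge\frac{f_M(t,u+\eta e_j)-f_M(t,u)-2C\tau}{\eta}.
$$

Choose $\eta$ and then $\tau_0$ so that $\mathbb E_\tau w_{0,j}\ge\mu_j-\varepsilon$ for all $\tau\le2\tau_0$ and all large $M$. This choice does not depend on $Q$.

Now fix $Q$ by Lemma 5.3. The function $\psi_j$ is increasing and $\gamma$-Lipschitz, and $w_{k,j}$ decreases stochastically in $\tau$. Using (S2) again, we get

$$
\mathbb E_{\tau_0}\psi_j(w_{k,j})\ge\psi_j(\mu_j)-2\gamma\varepsilon\qquad\text{for all }k,j.\tag{5.2}
$$

*Step 2: a dependent sampling scheme.* For small $s>0$ put $t'=t/(1-s)$. Consider the following law for the sets on one coset of $K$. With probability $s$ they all equal $H$. Otherwise they are independent with law $\nu_{t'}$.

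This law is a mixture in which $\nu_t^{\otimes K}$ has weight $1-s'$, where $s'\to0$ as $s\to0$. Under $\mathbb P_{\tau_0}$, all sets of a coset are replaced by $H$ with probability $\tau_0^{|K|}$. Fix $s$ so small that $t'<1$ and $s'\le\tau_0^{|K|}$. The law above is then stochastically dominated by $\mathbb P_{\tau_0}$.

Choose a power of two $q$ so that Lemma A.3 holds for $q^d$ summands, in dimension $|K||H|$, with tolerance $\varepsilon t$. In the system of size $qM$, draw the sets as follows. Mark each coset $c$ of $K$ in $\mathbb Z_M^d$ independently with probability $s$.

- If $c$ is unmarked, draw $A_k\sim\nu_{t'}$ independently for $k\in c$, and put $A_{k+Mr}=A_k$ for all $r$.
- If $c$ is marked, activate each $r\in[q]^d$ independently with probability $\varepsilon q^{-d}$. For active $r$, draw $A_{k+Mr}\sim\nu_{t'}$ independently for $k\in c$. For inactive $r$, leave these sets empty.

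Suppose instead that every frequency had its own independent mark, activation and draw. The sets would then be independent with law $\nu_{t''}$, where

$$
t''=t'(1-s+s\varepsilon q^{-d})=t+t's\varepsilon q^{-d}.
$$

Our scheme arises from this one by tying the marks, then the activations, and then the draws in unmarked cosets. By Lemma A.1, its information per tile is at most $f_{qM}(t'',u)$.

Now discard the samples in all marked cosets. By (S3), what remains is $q^d$ copies of a system of size $M$. Tie its draws within each coset of $K$. The common set on a coset then has law $s\delta_\emptyset+(1-s)\nu_{t'}=\nu_t$. By Lemma A.1 and (S3), the information per tile that remains is at least $f_{M/Q}(t,u)$.

*Step 3: the gain from marked cosets.* Restore the discarded samples one coset at a time. By (A.2), the gain from a marked coset $c$ is at least its gain when all other marked cosets are fully sampled. In that situation the existing SNRs do not depend on $r$. So the $q^d$ small systems are observed independently, with the same sets.

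Exactly one $r$ is active in $c$ with probability at least $\varepsilon(1-\varepsilon)$. Consider this event. By (5.1), the vector $(\hat V_{k+Mr,j})_{k\in c,\,j\in H}$ is a normalized sum of $q^d$ independent vectors. By (S1), each of them has error covariance $\operatorname{diag}(w_{k,j})$ and zero pseudo-covariance. The phases in (5.1) do not change this.

The new samples add SNR $\gamma(1-u_j)$ for $j\in A_{k+Mr}$. By Lemma A.3, the gain is at least

$$
\sum_{k\in c}\ \sum_{j\in A_{k+Mr}}\psi_j(w_{k,j})-\varepsilon t .
$$

The new sets are independent of the $w_{k,j}$, and each contains $j$ with probability $t'p_j$. The other cosets independently have the law considered at the start of Step 2. So (5.2) applies to them.

Sum over the $M^d/|K|$ cosets and divide by $(qM)^d$. Since all gains are nonnegative, we obtain

$$
f_{qM}(t'',u)\ge f_{M/Q}(t,u)+(t''-t)(1-\varepsilon)\Big[\sum_jp_j\psi_j(\mu_j)-(2\gamma|H|+1)\varepsilon\Big].
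$$

Let $M\to\infty$. By concavity, $\partial_t^+f(t,u)$ is at least the difference quotient between $t$ and $t''$. Finally let $\varepsilon\to0$. ∎

*Proof of Proposition 5.2.* For $0\le t<1$ put $p_j(t)=(1-t)p_j/(1-tp_j)$ and

$$
\Gamma(t,u)=\sum_j(1-tp_j)\,D(p_j(t)\|u_j),\qquad \Psi(t)=\min_{u\in(0,1)^H}\{f(t,u)+\Gamma(t,u)\}.
$$

Locally in $t$, the minimizers stay in a compact subset of $(0,1)^H$. Hence $\Psi$ is continuous. Direct calculation gives

$$
\partial_t\Gamma=-\sum_jp_j\log\frac{p_j(t)}{u_j},\qquad \partial_{u_j}\Gamma=(1-tp_j)\frac{u_j-p_j(t)}{u_j(1-u_j)} .
$$

Let $0<t<1$ and let $u$ be a minimizer. Then $\partial^+_{u_j}f\ge-\partial_{u_j}\Gamma$, which can be written as

$$
1+\frac{1-u_j}{1-tp_j}\partial_{u_j}^+f\ge\frac{p_j(t)}{u_j}.
$$

Lemma 5.4 now gives $\partial_t^+f\ge-\partial_t\Gamma$. By concavity, the left derivative of $f$ in $t$ satisfies the same bound. Using $u$ as a competitor at $t-\delta$, we obtain

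$$
\liminf_{\delta\downarrow0}\frac{\Psi(t)-\Psi(t-\delta)}\delta\ge0 .
$$

A continuous function with this property at every point is nondecreasing. The value $\Psi(0)$ is the minimum in the proposition. Also $\Psi(t)\le f(t,(p_j(t))_j)$, and the right-hand side tends to $f(1,0)$ as $t\to1$. ∎

### 5.6. Comparison with tiled images

For every $\eta>0$ there is a bounded, centred function $\Phi'$ of finitely many $\zeta_s$ with $\|\Phi-\Phi'\|_{L^2}\le\eta$. Let $X'$ be the field that it generates.

**Lemma 5.5.** *As $B\to\infty$, $\sup_N\langle\mathbb E(|\hat X|-B)_+^2\rangle\to0$. Consequently, there is a continuous nondecreasing function $\kappa$ with $\kappa(0)=0$ such that*

$$
\langle1_S\,\mathbb E|\hat X|^2\rangle\le\kappa(|S|/n)\qquad\text{for all }N\text{ and all }S\subseteq[N]^d.
$$

*Proof.* The field $X'$ is bounded, centred and finitely dependent. So its Fourier coefficients have uniformly bounded fourth moments. Also $\langle\mathbb E|\hat X-\hat X'|^2\rangle\le\eta^2$. This gives the first claim. The second follows from $|x|^2\le2B^2+2(|x|-B)_+^2$. ∎

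Let $N=ML$, and let $\tilde X$ be the image formed by placing the tiles $V_b$ side by side. Given a density $0<p<1$, use $p_j=p(j/L)$ in §5.3. We observe $\tilde X$ in two ways:

- the $\hat V_{k,j}$ with $j\in A_k$ at SNR $\gamma$, where the $A_k\sim\nu_1$ are independent;
- its ordinary Fourier transform, with SNR profile $z$.

Let $\tilde J_N(z)$ be the expected information per pixel. For constant $z=h$, it equals $L^{-d}f_M(1,0)$.

**Lemma 5.6.** *Fix $p$, $\gamma$, a continuous $a\ge0$, and numbers $\bar z,\varepsilon>0$. For every sufficiently large $L$ there is a tile $V$ such that, for all $N\ge L$:*

1. *$|I_L(z)-L^{-d}i(z)|\le\varepsilon$ for all profiles $z\le\bar z$ on $[L]^d$;*
2. *$|I_N(a)-L^{-d}i(a)|\le\varepsilon$;*
3. *$J_N(z)\ge\tilde J_N(z)-\varepsilon$ for all profiles $z\le\bar z$ on $[N]^d$.*

*In particular, $\mathcal I(a)$ exists.*

*Proof.* In each cube of side $L$, extend $\zeta$ periodically and apply $\Phi'$. This gives i.i.d. bounded, cyclically stationary arrays $V'_b$. They agree with $X'$ except near the faces of the cubes. So for large $L$, their mean squared distance from $X$ is at most $2\eta^2$ per pixel.

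Let $V=e^{i\phi}V'$, with $\phi$ uniform and independent. Then $V$ is a tile. The operator norm of its covariance is bounded by a constant that depends on $\Phi'$ but not on $L$.

Write $d_2$ for the quadratic Wasserstein distance. Since $X^L$ is circular, $d_2(V,X^L)\le d_2(V',X^L)$. The triangle inequality and a product coupling give

$$
d_2(X^N,\tilde X)\le3\sqrt{2n}\,\eta .
$$

For small $\eta$, Lemma A.2 now proves claim 1. It also lets us replace $X^N$ by $\tilde X$ in claims 2 and 3.

Put

$$
\tilde V_k=M^{-d/2}\sum_be^{-2\pi ik\cdot b/M}V_b,\qquad e_\theta=L^{-d/2}(e^{2\pi i\theta\cdot x})_{x\in[L]^d}.
$$

The Fourier coefficient of $\tilde X$ at $\omega=Mj+k$ is $e_{\omega/N}^*\tilde V_k$, whereas $\hat V_{k,j}=e_{j/L}^*\tilde V_k$. For fixed $k$, both families of vectors are orthonormal bases of $\mathbb C^H$.

By Lemma A.1, the information decreases if we take $\xi_{Mj+k}=1\{x_k\le p_{Mj+k}\}$, with one uniform variable $x_k$ for each $k$. Use the same $x_k$ to define $A_k$. The two sampling schemes then observe $\sqrt\gamma\,\Pi_k\tilde V_k$ and $\sqrt\gamma\,\Pi'_k\tilde V_k$ in white noise. Here $\Pi_k$ and $\Pi_k'$ are projections, diagonal in the respective bases. We have

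$$
\mathbb E\|\Pi_k-\Pi'_k\|_F^2=\sum_{j,j'}\Big|p\Big(\frac{Mj+k}N\Big)-p\Big(\frac{j'}L\Big)\Big|\,\big|e_{(Mj+k)/N}^*e_{j'/L}\big|^2 .
$$

For fixed $j$, the weights $|e_{(Mj+k)/N}^*e_{j'/L}|^2$ sum to one. Those with $j'/L$ at distance more than $\delta$ from $(Mj+k)/N$ have total $O_d(1/(\delta L))$. By uniform continuity of $p$, the double sum is $o(L^d)$, uniformly in $M$ and $k$.

The vector $\tilde V_k$ has the same covariance as $V$. So the two observed signals differ by $o(n)$ in mean square as $L\to\infty$. Lemma A.2 proves claim 3.

The same argument, with the multiplier $\sqrt a$ in place of the projections, proves claim 2. Claim 2 shows that $I_N(a)$ is a Cauchy sequence. ∎

Let $0<p<1$ and let $h\ge0$ be constant. Lemma 5.6 and Proposition 5.2 give, for all large $L$,

$$
\liminf_NJ_N(h)\ge\lim_N\tilde J_N(h)-\varepsilon\ge F_L(h)-2\varepsilon .
$$

By Lemma 5.1, $J_N(h)$ and $F_N(h)$ therefore have a common limit $J(h)$. It is concave in $h$. Moreover,

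$$
\big|\lim_N\tilde J_N(h)-J(h)\big|\le2\varepsilon\qquad\text{for all large }L.\tag{5.3}
$$

### 5.7. Regularity of the minimizer

Continue to assume $0<p<1$. Let $u^*$ be a minimizer for $F_N(h)$. Define the error profiles

$$
v^*=v(h+\gamma u^*),\qquad \bar v=\mathbb E\,v(h+\gamma\xi).
$$

For $h>0$, both are bounded by $1/h$. The first-order condition for $u^*$ is

$$
\gamma v^*=\frac{p-u^*}{u^*(1-u^*)} .\tag{5.4}
$$

**Lemma 5.7.** *Suppose that $J$ is differentiable at $h>0$, and let $\delta>0$. There is $L$ with the following property. For all large $N$, some trigonometric polynomial $\tilde v$, of degree less than $L$ in each variable and with $0\le\tilde v\le1/h$, satisfies*

$$
\langle|v^*-\tilde v|\rangle\le\delta,\qquad\langle|\bar v-\tilde v|\rangle\le\delta .
$$

*In particular, $\langle|v^*-\bar v|\rangle\to0$.*

*Proof.* Fix $0<\eta<h$ and $\varepsilon>0$. Choose $L$ and $V$ so that Lemma 5.6 holds with $\bar z=h+2\eta+\gamma$, and so that (5.3) holds at $h$, $h+\eta$ and $h+2\eta$.

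Consider the tiled system with constant $z=h+\eta$. Average its error covariance over the sets $A_k$. By (S1) and (S2), the result is diagonal in the coordinates $(k,j)$, with entries independent of $k$. In pixel coordinates it is thus block diagonal, with the same block $\Sigma\preceq h^{-1}\mathrm{Id}$ on every tile. Its diagonal in the ordinary Fourier basis is

$$
\tilde v(\theta)=e_\theta^*\Sigma e_\theta ,
$$

which is a polynomial of the required form.

Let $v$ be either $v^*$ or $\bar v$. For any profile $0\le z\le\eta$,

$$
J_N(h+z)\le J(h)+\langle zv\rangle+o(1),\qquad \eta\langle v\rangle\le J(h)-J(h-\eta)+o(1).\tag{5.5}
$$

For $\bar v$, these follow from (A.1). For $v^*$, use $u^*$ as a competitor for $F_N(h+z)$ and $F_N(h-\eta)$, and apply (A.1) and Lemma 5.1.

On the other hand, Lemma 5.6, (A.1) and (5.3) give

$$
J_N(h+z)\ge\tilde J_N(h)+\langle z\tilde v\rangle-\varepsilon\ge J(h)+\langle z\tilde v\rangle-3\varepsilon-o(1).
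$$

Take $z=\eta1_{\{\tilde v>v\}}$ and compare with (5.5). This yields $\langle(\tilde v-v)_+\rangle\le3\varepsilon/\eta+o(1)$. By (A.1) and (5.3) we also have

$$
\eta\langle\tilde v\rangle\ge J(h+2\eta)-J(h+\eta)-4\varepsilon-o(1).
$$

Since $|v-\tilde v|=v-\tilde v+2(\tilde v-v)_+$, we conclude that

$$
\langle|v-\tilde v|\rangle\le\frac{J(h)-J(h-\eta)}\eta-\frac{J(h+2\eta)-J(h+\eta)}\eta+\frac{10\varepsilon}\eta+o(1).
$$

The two quotients have the same limit as $\eta\to0$. Choose $\eta$ small, and then $\varepsilon$. ∎

*Proof of Theorem 3.1.* Lemma 5.1 gives $\limsup_N J_N(h)\le\mathcal J(p,\gamma,h)$ for every density $p$. For the reverse inequality, first take $0<p<1$, and let $h>0$ be a point where $J$ is differentiable.

The right-hand side of (5.4) is strictly decreasing in $u^*$. So $u^*=\Upsilon(p,v^*)$ for a continuous function $\Upsilon$. On the compact set $p(\mathbb T^d)\times[0,1/h]$, the function $\Upsilon$ is uniformly continuous and takes values in a compact subinterval of $(0,1)$.

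Put $\tilde u=\Upsilon(p,\tilde v)$, with $\tilde v$ from Lemma 5.7. Then $\langle|u^*-\tilde u|\rangle$ tends to zero with $\delta$, uniformly for large $N$. On that subinterval, the objective defining $F_N(h)$ is Lipschitz for the norm $\langle|\cdot|\rangle$, uniformly in $N$. Replacing $u^*$ by $\tilde u$ therefore changes it by an amount that tends to zero with $\delta$.

For fixed $\delta$, the functions $\tilde u$ lie in a compact subset of $C(\mathbb T^d)$. On this set the objective converges uniformly, because $|I_N(a)-I_N(a')|\le P\|a-a'\|_\infty$. Hence $J(h)\ge\mathcal J(p,\gamma,h)$. Both sides are Lipschitz in $h$, so the inequality holds for all $h\ge0$.

For a general density, put $p^\delta=(1-2\delta)p+\delta$. Replacing $p$ by $p^\delta$ changes $J_N$ by at most $\gamma P\delta$. Let $\mathsf h$ be the binary entropy. The quantity $D(p\|u)+\mathsf h(p)$ is nonnegative and affine in $p$. Therefore

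$$
\mathcal J(p^\delta,\gamma,h)\ge(1-2\delta)\Big(\mathcal J(p,\gamma,h)+\int\mathsf h(p)\Big)-\int\mathsf h(p^\delta).
$$

Letting $\delta\to0$ completes the proof. ∎

### 5.8. The error

*Proof of Theorem 3.2.* By (A.1), $J_N(h)-J_N(0)\le h\operatorname{mse}_N(p,\gamma)$. This gives the second inequality.

For the first, let $\pi_\omega$ be independent Bernoulli variables of mean $\delta$. Let $0<\varepsilon\le\delta$ and $a=\gamma\xi+\varepsilon\pi$. Write $a^{\omega,0}$ and $a^{\omega,1}$ for $a$ with $\pi_\omega$ set to $0$ and to $1$. By (A.1) and concavity in each coordinate,

$$
\varepsilon\delta\,\langle\mathbb Ev_\omega(a^{\omega,1})\rangle\le\mathbb EI_N(a)-J_N(0)\le J_N(\varepsilon\delta)-J_N(0).
$$

Hence $\limsup_N\langle\mathbb Ev_\omega(a^{\omega,1})\rangle\le\mathcal E(p,\gamma)$. Since $a^{\omega,0}\le a\le(\gamma+\delta)\max(\xi,\pi)$, we also have

$$
\langle\mathbb Ev_\omega(a^{\omega,0})\rangle\ge\operatorname{mse}_N(p+\delta(1-p),\gamma+\delta).
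$$

It remains to compare $a^{\omega,0}$ with $a^{\omega,1}$. The difference of the two errors is the mean squared change in the conditional mean of $\hat X_\omega$ caused by one observation of SNR $\varepsilon$. This observation carries information at most $\varepsilon\mathbb E|\hat X_\omega|^2$. Truncate $\hat X_\omega$ radially at level $B$, and apply Pinsker's inequality to the bounded part. This gives

$$
v_\omega(a^{\omega,0})-v_\omega(a^{\omega,1})\le2\mathbb E(|\hat X_\omega|-B)_+^2+4B^2\varepsilon\,\mathbb E|\hat X_\omega|^2 .
$$

Average over $\omega$. Let $\varepsilon\to0$ and then $B\to\infty$, using Lemma 5.5. ∎

## 6. Proofs Part II: Theorems 4.1 and 4.2

### 6.1. General image models

*Proof of Theorem 4.1.* The hypotheses remain true if $\gamma$ and $\Delta$ are slightly decreased. By Theorem 3.2, it therefore suffices to find, for each $\varepsilon>0$, a density $\bar p$ with

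$$
\int\bar p\le\mathcal I(\gamma)/\lambda+\varepsilon,\qquad\mathcal E(\bar p,\gamma)\le\Delta+2\varepsilon,\qquad\text{where }\lambda=\log(1+\gamma\Delta).
$$

Take small $\alpha>0$ and $0<\delta\le\alpha/2$. Call a density *admissible* if $\alpha\le p\le1-\alpha$. Choose an admissible $p$ that comes within $\delta^2$ of maximizing

$$
\Lambda(p)=\mathcal J(p,\gamma,0)-\lambda\int p .
$$

Compare $p$ with the constant density $\alpha$, and use $0\le\mathcal J(\cdot,\gamma,0)\le\mathcal I(\gamma)$. This gives $\int p\le\mathcal I(\gamma)/\lambda+\alpha+\delta^2/\lambda$. We take $\bar p=p+\delta$.

Let $h_0>0$ be a point where $\mathcal J(\bar p,\gamma,\cdot)$ is differentiable. Let $\bar v$ be the expected error profile for $(\bar p,h_0)$. By Lemma 5.7 and compactness, there is a continuous $\tilde v\geq0$ such that $\langle|\bar v-\tilde v|\rangle\le\delta$ along a subsequence of $N$. Consider the closed set

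$$
S=\{\tilde v\ge\Delta+\varepsilon,\ p\le1-3\alpha\}.
$$

We show that it has small measure.

Choose a continuous $\phi:\mathbb T^d\to[0,1]$ that equals one on $S$ and vanishes outside $\{\tilde v>\Delta,\ p<1-2\alpha\}$. Then $p'=p+\delta\phi$ is admissible, and $p'\le\bar p$. Let $0<h\le h_0$ be a point where $\mathcal J(p',\gamma,\cdot)$ is differentiable. Let $u^*$ and $v^*$ belong to $(p',h)$, as in §5.7.

By (5.4), we have $u^*\le p'$ and

$$
\frac{p'(1-u^*)}{u^*(1-p')}=1+\frac{p'-u^*}{u^*(1-p')}\ge1+\gamma v^* .
$$

Use $u^*$ as a competitor for the density $p$. By convexity of $D$ in its first argument, the value of $F_N(h)$ for $p'$ exceeds its value for $p$ by at least

$$
\delta\Big\langle\phi\log\frac{p(1-u^*)}{u^*(1-p)}\Big\rangle\ge\delta\langle\phi\log(1+\gamma v^*)\rangle-\frac{2\delta^2}\alpha .
$$

By Lemma 5.7, $v^*$ is asymptotically equal in the norm $\langle|\cdot|\rangle$ to the expected error profile for $(p',h)$. That profile is at least $\bar v$, since $p'\le\bar p$ and $h\le h_0$. Let $N\to\infty$ along the subsequence, and then let $h\to0$. We obtain

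$$
\delta^2\ge\Lambda(p')-\Lambda(p)\ge\delta c|S|-\gamma\delta^2-\frac{2\delta^2}\alpha,\qquad c=\log(1+\gamma(\Delta+\varepsilon))-\lambda>0 .
$$

Thus $|S|\le\delta(1+\gamma+2/\alpha)/c$, whatever the value of $h_0$.

We now bound $\bar v$ in three regions:

- where $p>1-3\alpha$, we have $\bar v_\omega\le1/\gamma+3\alpha\mathbb E|\hat X_\omega|^2$, and $1/\gamma<\Delta$;
- on $S$, we have $\bar v_\omega\le\mathbb E|\hat X_\omega|^2$;
- everywhere else, $\tilde v<\Delta+\varepsilon$.

Derivatives of concave functions converge at points where the limit is differentiable. So Lemma 5.5 gives

$$
\partial_h\mathcal J(\bar p,\gamma,h_0)=\lim_N\langle\bar v\rangle\le\Delta+\varepsilon+\delta+3\alpha P+\kappa(|S|).
$$

Choose $\alpha$ small, and then $\delta$, independently of $h_0$. Letting $h_0\to0$ finishes the proof. ∎

### 6.2. Piecewise constant images

*Proof of Theorem 4.2.* Let $\Pi$ be the orthogonal projection onto the span of the indicators of the cells, restricted to $[N]^d$. Given the partition, $X^N$ is Gaussian with covariance at least $\Pi$.

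The cells are almost surely finite. So the expected fraction of pixels whose cell leaves $[N]^d$ tends to zero. It follows that $n^{-1}\mathbb E\operatorname{rank}\Pi\to\rho$. It also follows that the diagonal of $\mathbb E\Pi$ in the Fourier basis differs from $p_*$ by $o(1)$, uniformly in $\omega$.

*Part (b).* Given the partition, write $X^N$ as the sum of a standard Gaussian vector in the range of $\Pi$ and an independent remainder. Reveal the partition and the remainder to the estimator. The minimal squared error is then the dimension of $\ker A_N\cap\operatorname{ran}\Pi$. This is at least $\operatorname{rank}\Pi-Rn$.

*Part (a).* We first bound $\mathcal I$ from both sides. Let $u:\mathbb T^d\to(0,1)$ be continuous. Let $T$ be the Fourier multiplier with symbol $\gamma u$, and let $E$ be an isometry onto the range of $\Pi$. Conditioning on the partition can only decrease the information. Hence

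$$
nI_N(\gamma u)\ge\mathbb E\log\det(E^*TE)\ge\mathbb E\operatorname{tr}(\Pi\log T).
$$

The second step is Jensen's inequality, applied in an eigenbasis of $E^*TE$. Therefore

$$
\mathcal I(\gamma u)\ge\int p_*\log(\gamma u).\tag{6.1}
$$

For an upper bound, reveal which neighbouring pixels of $[N]^d$ lie in the same cell. This costs at most $dn\log2$. It splits $[N]^d$ into connected pieces on which $X$ is constant, and their expected number is $(\rho+o(1))n$. At SNR $\gamma$, a piece of size $\ell$ contributes at most $\log(1+\gamma\ell)\le\log(1+\gamma)+\ell$. Thus

$$
\mathcal I(\gamma)\le\rho\log(1+\gamma)+d\log2+1 .\tag{6.2}
$$

If all cells are single pixels, then $p\equiv1$ and there is nothing to prove. Otherwise $p_*<1$ almost everywhere. Put $p'=p_*+\frac\delta2(1-p_*)$. By Theorem 3.2 it suffices to show that $\mathcal E(p',\gamma)\to0$ as $\gamma\to\infty$.

Let $\gamma\ge1$, and let $u$ come within $\eta\le1$ of the infimum defining $\mathcal J(p',\gamma,0)$. This infimum is at most $\mathcal I(\gamma)$. Combine (6.1) and (6.2) with the inequality $D(p'\|u)\ge p'\log(1/u)-\log2$. Since $\int p_*=\rho$, the terms in $\log\gamma$ cancel. We are left with

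$$
\frac\delta2\int(1-p_*)\log\frac1u\le C_d ,
$$

where $C_d$ depends only on $d$. Consequently the set $\{u\le\gamma^{-1/2}\}$ has measure at most a quantity $\beta(\gamma)$, independent of $u$, which tends to zero as $\gamma\to\infty$.

Outside this set, $v_\omega(\gamma u)\le\gamma^{-1/2}$. By (A.1) and Lemma 5.5,

$$
\mathcal J(p',\gamma,h)-\mathcal J(p',\gamma,0)\le\mathcal I(h+\gamma u)-\mathcal I(\gamma u)+\eta\le h\big(\gamma^{-1/2}+\kappa(\beta(\gamma))\big)+\eta .
$$

Let $\eta\to0$ and then $h\to0$. This gives $\mathcal E(p',\gamma)\le\gamma^{-1/2}+\kappa(\beta(\gamma))$, which tends to zero. ∎

## Appendix A. Preliminary results on Gaussian channels

Let $U\in\mathbb C^\ell$ have finite variance and let $W$ be side information. For a matrix $T\succeq0$, put $g(T)=I(U;T^{1/2}U+Z\mid W)$. Let $\Sigma(T)$ be the covariance of the error of the conditional mean.

Two independent observations with matrices $T$ and $T'$ are equivalent to one with matrix $T+T'$. So $\Sigma$ is nonincreasing. The I–MMSE relation [9, 20] states that

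$$
\frac d{ds}g(T+sT')=\operatorname{tr}\big(T'\Sigma(T+sT')\big)\qquad\text{for }T'\succeq0.
$$

It follows that $g$ is concave in every direction $T'\succeq0$, and that

$$
\operatorname{tr}\big(T'\Sigma(T+T')\big)\le g(T+T')-g(T)\le\operatorname{tr}\big(T'\Sigma(T)\big),\tag{A.1}
$$

$$
g(T+T')-g(T)\ \text{ is nonincreasing in }T.\tag{A.2}
$$

The next lemma is a case of Lorentz's rearrangement inequality [17].

**Lemma A.1 (Tying variables).** *Let $x_1,\dots,x_r$ be i.i.d. real random variables. Let $T_1,\dots,T_r$ be bounded functions with positive semidefinite values, all nondecreasing or all nonincreasing. Then*

$$
\mathbb Eg\Big(T+\sum_iT_i(x_1)\Big)\le\mathbb Eg\Big(T+\sum_iT_i(x_i)\Big).
$$

*Proof.* For $r=2$, put $G(x,y)=g(T+T_1(x)+T_2(y))$. By (A.2), $G(x,x)+G(y,y)\le G(x,y)+G(y,x)$. Take expectations. For larger $r$, tie the variables one at a time. ∎

The following is a version of the continuity estimate of Polyanskiy & Wu [21].

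**Lemma A.2 (Continuity).** *If $U,U'\in\mathbb C^\ell$ have finite variance and $w=d_2(U,U')$, then*

$$
|I(U;U+Z)-I(U';U'+Z)|\le2\sqrt\ell\,w+w^2 .
$$

*Proof.* Let $\varphi$ be the density of $U+Z$. The function $-\log\varphi(y)-\|y\|^2$ is concave. The real gradient of $-\log\varphi$ is $2\mathbb E[Z\mid U+Z=y]$, whose $L^2$ norm is at most $2\sqrt\ell$. Take an optimal coupling of $U$ and $U'$, independent of $Z$. The differential entropy of $U'+Z$ is at most

$$
-\mathbb E\log\varphi(U'+Z)\le-\mathbb E\log\varphi(U+Z)+2\sqrt\ell\,w+w^2 .
$$

Now exchange the roles of $U$ and $U'$. ∎

**Lemma A.3 (Conditional central limit theorem).** *Fix $\ell,B,\gamma$ and $\varepsilon>0$. The following holds for all sufficiently large $r$. Let $(U_b,W_b)$, $1\le b\le r$, be independent pairs, with $U_b\in\mathbb C^\ell$ and $\mathbb E\|U_b\|^4\le B$. Suppose that all the errors $U_b-\mathbb E[U_b\mid W_b]$ have covariance $\Sigma$ and zero pseudo-covariance. Put $S=r^{-1/2}\sum_bU_b$. Then, for every $0\preceq T\preceq\gamma\,\mathrm{Id}$,*

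$$
I(S;T^{1/2}S+Z\mid W_1,\dots,W_r)\ge\log\det(\mathrm{Id}+T\Sigma)-\varepsilon .
$$

*Proof.* Otherwise there is a sequence of counterexamples along which $r\to\infty$ and both $\Sigma$ and $T$ converge. Given the $W_b$, the errors are independent and centred.

The conditional real covariance matrix of their normalized sum is an average of independent matrices with bounded second moments. So it converges in probability to that of the circular Gaussian law with the limiting covariance. The conditional fourth-moment Lyapunov sum has expectation $O(1/r)$.

By Lyapunov's theorem and the convergence of second moments, the centred conditional law of $S$ converges to this Gaussian law in $d_2$, in probability. Lemma A.2 and Fatou's lemma give a contradiction. ∎

**Theorem A.4 (Hypercontractivity [19, Ch. 10]).** *Consider a finite product of finite probability spaces, in each of which every outcome has probability at least $\lambda$. Put $\sigma=\lambda^{1/4}/\sqrt3$. Every real function $g$, with Efron–Stein decomposition $\sum_Sg_S$, satisfies*

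$$
\sum_S\sigma^{2|S|}\|g_S\|_2^2\le\|g\|_{4/3}^2 .
$$
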